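\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\C{{\mathbb C}}
\def\CP{{\mathbb{CP}}}

\title[Maximal $A_k$ singularities]{Maximal $A_k$ singularities of pseudoholomorphic plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a pseudoholomorphic plane curve of degree $d$ can have a singular point of type $A_k$ if and only if $k\leq\lceil \frac34(d-1)^2\rceil$. The construction views a torus link as a two-stranded cable in two different ways. It also yields the exact smooth cobordism distance between the torus knots $T(m,m+1)$ and $T(2,N)$, for all $m$ and $N$.
\end{abstract}

\maketitle

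\section{Introduction}

It is a classical problem to decide how degenerate a double point of a plane curve of degree $d$ can be. A double point has type $A_k$ if it is modelled on $y^2=x^{k+1}$. For algebraic curves, the largest possible $k$ is known only in small degrees. Gusein-Zade and Nekhoroshev~\cite{GN} gave an upper bound of order $\frac34d^2$, and Orevkov~\cite{O} constructed algebraic curves with $k\approx\frac{7}{12}d^2$. Orevkov also studied the problem for pseudoholomorphic curves, where he reached $k\approx\frac23d^2$. To our knowledge, even the leading coefficient has remained open in that setting. Here we give the exact answer.

By a \emph{pseudoholomorphic curve} we mean a reduced closed $J$-holomorphic curve in $\CP^2$, for some almost complex structure $J$ tamed by the Fubini--Study form. Its singular points have the topological types of complex curve singularities~\cite{MW}.

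\begin{theorem}
\label{curves}
Let $d\geq2$ and $k\geq 1$. There exists a pseudoholomorphic curve of degree $d$ with a singular point of type $A_k$ if and only if
$$k\leq\left\lceil \tfrac34(d-1)^2\right\rceil.$$
In that case, the curve can be chosen to have no other singular point.
\end{theorem}

For $d=2,3,\ldots,10$, the bound takes the values
$$1,\ 3,\ 7,\ 12,\ 19,\ 27,\ 37,\ 48,\ 61.$$
The first five are the known maxima for algebraic curves. We do not know whether the later ones are attained algebraically, so the algebraic problem remains open. However, Theorem~\ref{curves} shows that no argument valid for pseudoholomorphic curves can improve the bound in any degree.

As in~\cite{O}, the problem can be phrased in terms of braids. Let $\sigma_1,\ldots,\sigma_{d-1}$ be the Artin generators of the braid group $B_d$, and let $\Delta_d^2$ be the full twist. A braid is \emph{quasipositive} if it is a product of conjugates of the $\sigma_i$.

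\begin{theorem}
\label{braids}
Let $d\geq2$. The braid $\sigma_1^{-N}\Delta_d^2$ is quasipositive if and only if
$$N\leq\left\lceil \tfrac34(d-1)^2\right\rceil+1.$$
\end{theorem}

The same gap between $\frac23$ and $\frac34$ appears in the study of torus knots. For knots $K$ and $K'$, let $d_\chi(K,K')$ be twice the least genus of a smooth, connected, oriented cobordism between them. Feller~\cite{F} determined the distance from $T(2,N)$ to the torus knots of braid index $3$ and $4$. Baader, Feller, Lewark and Zentner~\cite{BFLZ} treated braid index~$6$. For general $m$, Feller showed that the distance from $T(2,N)$ to $T(m,m+1)$ is twice the difference of their genera as long as $N$ is at most about $\frac23m^2$. The range in which this holds turns out to end at about $\frac34m^2$.

\begin{theorem}
\label{knots}
Let $p\geq2$ be even, let $q\geq3$ satisfy $q\equiv\pm1 \pmod p$, and let $N\geq1$ be odd. Then
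$$d_\chi(T(p,q),T(2,N))=\max\left\{(p-1)(q-1)-(N-1),\ N-1-\tfrac12p(q-1)\right\}.$$
In particular, for all $m\geq2$,
$$d_\chi(T(m,m+1),T(2,N))=\max\left\{m(m-1)-(N-1),\ N-1-2\left\lfloor\tfrac{m^2}{4}\right\rfloor\right\}.$$
\end{theorem}

\begin{remark}
Baader, Lewark, Misev and Tru\"ol~\cite{BLMT} proved that the \emph{locally flat} distance between $T(m,m+1)$ and $T(2,N)$ is $N-\frac12m^2$, up to an affine error in $m$, provided $N\geq\frac34m^2$. Their cobordisms come from McCoy's twisting method~\cite{MC}, and hence from Freedman's disc theorem. By Theorem~\ref{knots}, smooth cobordisms do equally well in this range, up to an error of the same size.
\end{remark}

Our construction is based on the cabling idea of~\cite{BLMT}. There, a thick torus knot is viewed as a cable of a smaller one, the companion is simplified step by step, and the twisting of the parallel strands accounts for the thin torus knot. We follow this plan with saddle moves in place of null-homologous twists. The new ingredient is to use two cable structures at once. The upper bound in Theorem~\ref{curves} is largely known: for even $d$ it is the bound of~\cite{GN}, and for cuspidal curves it follows from the Heegaard Floer obstructions in~\cite{BCG1,BHL}. We include a short version of the latter argument that covers all $d$ and $k$.

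\section{Collecting twists in two cables}

Let $\delta_m=\sigma_1\sigma_2\cdots\sigma_{m-1}$, so that $\Delta_m^2=\delta_m^m$ and the closure of $\delta_m^q$ is $T(m,q)$. We regard $B_m$ as a subgroup of $B_{m+1}$.

For positive braids, we write $\beta\succeq\gamma$ if $\gamma$ arises from $\beta$ by repeatedly choosing a positive word for the braid and deleting a letter from it. This relation is transitive, and it is preserved by multiplication with positive braids on either side. Since $u\sigma_iv=uv\,(v^{-1}\sigma_iv)$, the relation $\beta\succeq\gamma$ implies that $\gamma^{-1}\beta$ is quasipositive. On the closure of the braid, each deletion is a saddle move.

We group the strands of $B_{2n}$ into the pairs $\{1,2\},\{3,4\},\ldots,\{2n-1,2n\}$. A \emph{twist} is a positive word $t$ in the commuting generators $\sigma_1,\sigma_3,\ldots,\sigma_{2n-1}$, and $|t|$ denotes its length. For $n\geq2$, we abbreviate
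$$\delta=\delta_{2n},\quad \eta=\delta_{2n-2},\quad x=\sigma_{2n-3},\quad y=\sigma_{2n-2},\quad z=\sigma_{2n-1}.$$
Thus $\delta=\eta yz$. The block $yxzy$ is a crossing of the last two pairs. It satisfies
\begin{equation}
\label{block}
\delta^2=\eta^2\cdot yxzy \qquad\text{and}\qquad yxzy\cdot z=x\cdot yxzy.
\end{equation}
For the second identity, compute $yx(zyz)=(yxy)zy=xyxzy$. For the first, write $\eta=wx$, where $w$ commutes with $y$ and $z$. Then
$$\delta^2=\eta w\cdot yzxyz=\eta w\cdot yxzyz=\eta wx\cdot yxzy.$$
Iterating the first identity exhibits $\delta^2$ as the two-stranded cable of $\delta_n$, with one full twist added. In particular, $T(2n,2s)$ is a cable of $T(n,s)$.

We have $\delta\sigma_i=\sigma_{i+1}\delta$ for $i\leq 2n-2$. Moreover $\delta^2\sigma_{2n-1}=\sigma_1\delta^2$, by~\eqref{block} and induction on $n$. So conjugation by $\delta^2$ permutes the generators $\sigma_1,\sigma_3,\ldots,\sigma_{2n-1}$ cyclically. Conjugation by $\eta^2$ permutes them as well, fixing $z$. In other words, twists slide through $\delta^2$ and through $\eta^2$, in either direction, without changing their length.

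Shifting all pairs cyclically by one strand gives a second cable structure on $\delta^2$, in which the letter $y$ plays the role of a twist. A single factor $\delta$ exchanges the two structures. Concretely, $y\delta=\delta x$, and therefore
\begin{equation}
\label{shift}
y\,\delta^{2s+1}=\delta^{2s+1}x'
\end{equation}
for a twist $x'$ of length one. This lets us keep three of the four letters of a block $yxzy$. The letters $x$ and $z$ are twists of the first cable, and the last $y$ is a twist of the second cable, which~\eqref{shift} hands over to the first. We use this to remove the strands of the companion one by one.

\begin{lemma}
\label{collect}
For all $n\geq1$ and $s\geq0$, there is a twist $t\in B_{2n}$ with
$$\delta_{2n}^{2s+1}\succeq t\qquad\text{and}\qquad |t|=(3n-1)s+n.$$
\end{lemma}

\begin{proof}
For $n=1$, take $t=\sigma_1^{2s+1}$. For $n\geq2$, we claim that there are twists $u,v$ with
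\begin{equation}
\label{stage}
\delta^{2s+1}\succeq u\,\eta^{2s}\delta\,v\qquad\text{and}\qquad |u|+|v|=3s.
\end{equation}
This is clear for $s=0$. If it holds for $s$, then~\eqref{block} and~\eqref{shift} give
$$\delta^{2s+3}=\eta^2\,yxzy\,\delta^{2s+1}=\eta^2\,yxz\,\delta^{2s+1}x'\succeq\eta^2\,(xzu)\,\eta^{2s}\delta\,(vx').$$
Sliding the twist $xzu$ to the left through $\eta^2$ proves the claim for $s+1$.

Since $\delta=\eta yz\succeq\eta z$, we deduce from~\eqref{stage} that $\delta^{2s+1}\succeq u\,\eta^{2s+1}zv$. By induction on $n$, we have $\eta^{2s+1}\succeq t'$ for a twist $t'$ of length $(3n-4)s+n-1$. The twist $t=ut'zv$ then has length $(3n-1)s+n$.
\end{proof}

The twist in Lemma~\ref{collect} is spread over all $n$ pairs. One further factor $\delta^2$ gathers it in the first pair.

\begin{lemma}
\label{gather}
For all $n\geq1$ and every twist $t\in B_{2n}$,
$$\delta_{2n}^2\,t\succeq\sigma_1^{|t|+2n}.$$
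\end{lemma}

\begin{proof}
For $n=1$, the two sides are equal. For $n\geq2$, write $t=z^jt'$, where $t'$ is a twist in $B_{2n-2}$. Note that $yxzy\succeq yxy=xyx\succeq x^2$. By~\eqref{block},
$$\delta^2t=\eta^2\,yxzy\,z^jt'=\eta^2x^j\,yxzy\,t'\succeq\eta^2\,x^{j+2}t'.$$
Here $x^{j+2}t'$ is a twist in $B_{2n-2}$ of length $|t|+2$, so the lemma follows by induction on $n$.
\end{proof}

Together, the two lemmas show that for all $n\geq1$, all $s\geq0$ and every twist $t\in B_{2n}$,
\begin{equation}
\label{main}
\delta_{2n}^2\;t\;\delta_{2n}^{2s+1}\succeq\sigma_1^{|t|+(3n-1)s+3n}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{braids}, construction]
The largest value of $N$ in the statement is $3n^2-3n+2$ for $d=2n$, and $3n^2+1$ for $d=2n+1$. It suffices to show that $\Delta_d^2\succeq\sigma_1^N$ for this value. The case $d=2$ is trivial.

Let $a=\sigma_1\sigma_3\cdots\sigma_{2n-1}$. This twist has length $n$ and commutes with $\delta_{2n}^2$. For $d=2n\geq4$, we use $\delta_{2n}\succeq a$ and apply~\eqref{main} with $s=n-2$:
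$$\Delta_d^2=\delta_{2n}^{2}\,\delta_{2n}\,\delta_{2n}^{2n-3}\succeq\delta_{2n}^2\,a\,\delta_{2n}^{2n-3}\succeq\sigma_1^{3n^2-3n+2}.$$
For $d=2n+1$, we apply~\eqref{main} with $s=n-1$:
\begin{align*}
\Delta_d^2&=\delta_{2n}^{2n}\,(\sigma_{2n}\cdots\sigma_2\sigma_1)(\sigma_1\sigma_2\cdots\sigma_{2n})\\
&\succeq\delta_{2n}^{2n}\,a\,\delta_{2n}=\delta_{2n}^2\,a\,\delta_{2n}^{2n-1}\succeq\sigma_1^{3n^2+1}.\qedhere
\end{align*}
\end{proof}

The use of two cable structures was suggested by the algebraic curve
$$X^{2n}+Y^{2n}+Z^{2n}=2(X^nY^n+Y^nZ^n+Z^nX^n),$$
known from work of Persson~\cite{P} and Hirano~\cite{H}. It has $n$ singular points of type $A_{n-1}$ on each coordinate line, and two of these lines correspond to our two cables. Its total Milnor number $3n^2-3n$ misses the bound of Theorem~\ref{curves} only by one, but it is spread over $3n$ points.

\section{No room for further twists}

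For the converse, we need the concordance invariants $V_i(K)$, $i\geq0$, from knot Floer homology. We use the following facts.
\begin{enumerate}
\item[(a)] Let $e>0$ and $0\leq i\leq e/2$. Consider the spin$^c$ structure on the trace of $e$-surgery on $K$ whose first Chern class takes the value $2i-e$ on a generator of the second homology. The correction term of its restriction to $S^3_e(K)$ is
$$\frac{(e-2i)^2-e}{4e}-2V_i(K),$$
see~\cite[Proposition~1.6]{NW}. This number is zero if the restriction extends over a smooth rational homology ball bounded by $S^3_e(K)$, see~\cite{OS}.
\item[(b)] If there is a smooth cobordism of genus $g$ between the knots $K$ and $K'$, then $V_{i+g}(K')\leq V_i(K)$, see~\cite{BCG2}.
\item[(c)] We have $V_i(T(2,2l+1))=\max\{0,\lceil(l-i)/2\rceil\}$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{braids}, obstruction]
Suppose that $N\geq1$ and that
$$\Delta_d^2=\sigma_1^Nw_1\cdots w_r,$$
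where each $w_j$ is conjugate to a generator. Comparing exponent sums gives $r=d(d-1)-N$. Write $N+\epsilon=2l+1$ with $\epsilon\in\{0,1\}$.

Attach one band to the closure $T(d,d)$ for each factor $w_j$, so as to cancel that factor. If $\epsilon=1$, attach one more band, which adds a crossing to $\sigma_1^N$. These $r+\epsilon$ disjoint bands turn $T(d,d)$ into the split union of $T(2,2l+1)$ and $d-2$ trivial components. Capping off the latter with discs gives a cobordism $S$ from $T(d,d)$ to $T(2,2l+1)$.

The surface $S$ is connected. Indeed, every component of $S$ meets $T(d,d)$. A component missing $T(2,2l+1)$ would bound a nonempty proper sublink of $T(d,d)$ having linking number zero with the remaining components, and there is no such sublink. Consequently, some $d-1$ of the bands fuse $T(d,d)$ into a knot~$K$. The other bands and the discs form a cobordism from $K$ to $T(2,2l+1)$. Its genus $g$ satisfies
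$$2g=r+\epsilon-(d-1)-(d-2)=(d-1)(d-2)+1+\epsilon-N.$$
Since $2l=N+\epsilon-1$, we obtain
\begin{equation}
\label{count}
l-g=N-1-\binom{d-1}{2}.
\end{equation}

Now consider $d$ lines through one point of $\CP^2$. They meet the boundary of a small ball around that point in $T(d,d)$, and they form $d$ disjoint discs outside the ball. Adding the $d-1$ fusion bands, we see that $K$ bounds a smooth disc of degree $d$ in the complement of a smaller ball. Hence the trace of $d^2$-surgery on $K$ embeds in $\CP^2$, with a generator of its second homology representing $d$ times the class of a line. The complement of the trace is a rational homology ball.

Let $c$ be the odd number among $d-1$ and $d$, and set $i=\frac12d(d-c)$. There is a spin$^c$ structure on $\CP^2$ whose first Chern class takes the value $-c$ on a line. On the generator of the trace, it takes the value $-cd=2i-d^2$. By~(a), we get $2V_i(K)=\frac14(c^2-1)$. By~(b) and~(c),
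$$l-g-i\leq 2V_{i+g}(T(2,2l+1))\leq2V_i(K),$$
and so
$$l-g\leq\frac{d(d-c)}{2}+\frac{c^2-1}{4}=\left\lfloor\frac{d^2}{4}\right\rfloor.$$
Together with~\eqref{count}, this gives
$$N-1\leq\binom{d-1}{2}+\left\lfloor\frac{d^2}{4}\right\rfloor=\left\lceil\tfrac34(d-1)^2\right\rceil.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{curves}]
We apply Theorem~\ref{braids} through the standard correspondence between curves and factorizations of the full twist, see~\cite{KK,O}. We recall both directions.

Let $C$ be a pseudoholomorphic curve of degree $d$ with a point of type $A_k$. By~\cite{G}, the $J$-holomorphic lines through a generic point of $\CP^2$ form a pencil. The braid monodromy of $C$ with respect to this pencil writes $\Delta_d^2$ as a product of conjugates of local braids, one for each critical point of the projection of $C$. All local braids are quasipositive, and the one belonging to the point of type $A_k$ is $\sigma_1^{k+1}$. Since $\Delta_d^2$ is central, it follows that $\sigma_1^{-(k+1)}\Delta_d^2$ is quasipositive. Theorem~\ref{braids} now gives the bound on $k$.

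Conversely, if $k$ satisfies the bound, then Theorem~\ref{braids} provides a factorization $\Delta_d^2=\sigma_1^{k+1}w_1\cdots w_r$, with each $w_j$ conjugate to $\sigma_1$. We build a surface in $\C^2$, with coordinates $(X,Y)$, of degree $d$ over the $X$-axis. Choose disjoint small discs in that axis, centred at $X_0,\ldots,X_r$. Over the first disc, take the curve $Y^2=(X-X_0)^{k+1}$. Over the others, take the curves $Y^2=X-X_j$. In each case, add $d-2$ disjoint horizontal sheets. Outside a large disc, take the $d$ lines $Y^d=X^d$, whose monodromy is $\Delta_d^2$. The factorization says precisely that these pieces can be joined, over the remaining compact region, by a smooth family of $d$ distinct points in $\C$.

The closure of this surface in $\CP^2$ has degree $d$. It is smooth except for one point of type $A_k$. Rescale the coordinate $Y$ by a small positive constant. The algebraic pieces stay algebraic, and the joining sheets become $C^1$-close to the $X$-axis, hence symplectic. The resulting surface is symplectic, and it is algebraic near its singular point. It is therefore $J$-holomorphic for some tame $J$ which is standard near that point.
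\end{proof}

\begin{proof}[Proof of Theorem~\ref{knots}]
Write $p=2n$ and $q=2s+3$. Applying~\eqref{main} with the empty twist, we get $\delta_p^q\succeq\sigma_1^{N_0}$, where
$$N_0=(3n-1)s+3n=\tfrac14(3p-2)(q-1)+1.$$
So $(p-1)q-N_0$ saddles and $p-2$ discs lead from $T(p,q)$ to $T(2,N_0)$. Another $|N-N_0|$ saddles lead on to $T(2,N)$. The resulting cobordism is connected, since it starts at a knot and no component is born along the way. Twice its genus is
$$(p-1)(q-1)-(N_0-1)+|N-N_0|.$$
This equals the first term of the maximum in the theorem if $N\leq N_0$, and the second term if $N\geq N_0$.

It remains to see that both terms are lower bounds. For the first term, this follows from the local Thom conjecture~\cite{KM}, by which the smooth $4$-genus of a torus knot equals its genus. For the second, we use the concordance homomorphism $\upsilon=\Upsilon(1)$, whose absolute value is at most the smooth $4$-genus~\cite{OSS}. By~\cite{OSS} and~\cite{FK}, we have $\upsilon(T(m,m+1))=-\lfloor m^2/4\rfloor$ and
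$$\upsilon(T(m,j+m))=\upsilon(T(m,j))+\upsilon(T(m,m+1))$$
for coprime positive integers $m,j$. This gives $\upsilon(T(2,N))=-\frac12(N-1)$. It also gives $\upsilon(T(p,q))=-\frac14p(q-1)$ for $q\equiv\pm1\pmod p$, starting from $T(p,1)$ or $T(p,p-1)$. Hence
$$d_\chi(T(p,q),T(2,N))\geq2\upsilon(T(p,q))-2\upsilon(T(2,N))=N-1-\tfrac12p(q-1).$$

The formula for $T(m,m+1)$ is the case $(p,q)=(m,m+1)$ if $m$ is even, and the case $(p,q)=(m+1,m)$ if $m$ is odd.
\end{proof}

\end{document}
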